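# The regular simplex is the optimal Gaussian quantizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le n\le d+1$. We prove that the best $n$-point quantizer of the standard Gaussian measure on $\mathbb R^d$ is a regular simplex centred at the origin. This holds for every $L^p$ error with $p\ge1$, in particular for $k$-means and $k$-medians, and there is no other local optimum. The points are not assumed to have equal norms. The same configuration maximizes the Gaussian measure of a union of $n$ congruent balls. Optimality extends to a class of radial densities that includes the uniform density on a ball.

## 1. The problem and the results

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$ and let $X\sim\gamma$. The quantization problem asks for points $v_1,\dots,v_n$ that minimize
$$\mathbb E\min_i|X-v_i|^p .$$
For $p=2$ the solutions are called optimal $n$-means, or principal points. They are the optimal fixed-rate codes for a Gaussian source. See [2] for background.

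A *centred regular simplex of radius $t$* is a configuration $v_i=tu_i$, where the $u_i$ are unit vectors with $\langle u_i,u_j\rangle=-1/(n-1)$ for $i\ne j$. It exists when $n\le d+1$ and is then the natural candidate.

### Previous results

For $d=1$, the locally optimal quantizer is unique (Trushkin [3], Kieffer [4]). Flury [5] solved the case $n=p=2$ in every dimension. For $d\ge2$ and $n\ge3$, candidates have been found numerically [5, 6], but I know of no earlier proof of optimality. Gray and Karnin [7] found numerically that a Gaussian source in higher dimensions can have several distinct local optima.

The strongest related theorems concern points of **equal norm**. Mulgund proved the weak simplex conjecture [8] and then the stochastic domination of Gaussian maxima by the regular simplex [9]. The spherical cap conjecture, which implies both, was recently proved in [10]: the regular simplex maximizes the area covered by $d+1$ equal caps on $S^{d-1}$.

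By conditioning on $|X|$, the cap theorem shows that the regular simplex is the best quantizer among those lying on a sphere about the origin. It does not compare points of different norms. This restriction matters: in channel coding, the simplex ceases to be optimal once the norms may vary under an average energy constraint (Steiner [11]).

### New results

Throughout, $d\ge2$ and $2\le n\le d+1$, except in Corollary 4. Let $M_n$ be the expected maximum of $n$ independent standard normal variables.

**Theorem 1.** *For every $p\ge1$, the function $v\mapsto\mathbb E\min_i|X-v_i|^p$ on $(\mathbb R^d)^n$ has exactly one local minimizer up to orthogonal maps. It is the global minimizer, and it is a centred regular simplex. For $p=2$ its radius is $\sqrt{n/(n-1)}\,M_n$, and*
$$\min_v\ \mathbb E\min_i|X-v_i|^2=d-\frac n{n-1}M_n^2 .$$

More generally, consider
$$D(v)=\int_{\mathbb R^d}\varphi\big(\min_i|x-v_i|\big)\,f(|x|^2/2)\,dx .$$
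Call the pair $(f,\varphi)$ *admissible* if the following hold.

- $f=e^{-U}$, where $U:[0,\infty)\to\mathbb R$ is convex and $C^1$, tends to $\infty$, and has a derivative of at most polynomial growth.
- $\varphi(s)=\int_0^s k$, where $0<k(s)\le Ce^{Cs}$ for $s>0$.
- Either **(A)** $U$ is nondecreasing and $k$ is log-concave, or **(B)** $k(s)=s\,\kappa(s^2/2)$ with $\kappa$ log-concave.

**Theorem 2.** *For an admissible pair, $D$ attains its minimum, and every local minimizer is a centred regular simplex of positive radius.*

**Theorem 3.** *Let $\nu$ be a probability measure on $\mathbb R^d$ with density $f(|x|^2/2)$, where $f\ge0$ is log-concave on $[0,\infty)$. Each of the following problems is solved by a centred regular simplex of some radius $t\ge0$.*

1. *Maximize $\nu\big(\bigcup_{i=1}^nB(v_i,R)\big)$, for a given $R>0$.*
2. *Minimize $\int\min_i|x-v_i|^p\,d\nu$, for a given $p\ge2$. If $f$ is nonincreasing, any $p\ge1$ is allowed.*

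Theorem 3 covers uniform distributions on balls and on spherical shells. The cap inequality of [10] is the thin-shell limit of part 1, as we show in Section 6.

**Corollary 4.** *For all $d\ge1$, $n\ge2$ and every partition of $\mathbb R^d$ into sets $A_1,\dots,A_n$ of positive measure,*
$$\sum_{i=1}^n\frac1{\gamma(A_i)}\Big|\int_{A_i}x\,d\gamma\Big|^2\le\frac n{n-1}M_n^2 .$$
*Equality holds exactly for the Voronoi partitions of centred regular simplices, up to null sets.*

For parts of equal measure, the left side is $n$ times the derivative of the noise stability at correlation zero. Thus the standard simplex conjecture of Isaksson and Mossel [12] holds to first order for every $n$. Heilman [13] treated $n=3$ at small correlation. We claim nothing here about nonzero correlation.

### Method

Kabluchko and Seidel [1] study a polytope by placing it at a fixed height and passing to the cone that it spans. A similar cone appears here, over the parameter interval of a family of Voronoi cells.

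Reflect one cell across the wall it shares with a neighbour. The two cells are then the ends of a family of polyhedra with a common base, indexed by $\lambda\in[-1,1]$. The constraints are bilinear in $\lambda$ and the height $\zeta$ above the base. On the cone spanned by $[-1,1]\times\{1\}$, with coordinates $(\lambda\zeta,\zeta)$, they become affine. So does the term in the density that records the difference between the norms of the two points. Log-concavity on this cone gives a reverse Cauchy–Schwarz inequality for a certain matrix. At a local minimum that matrix is positive semidefinite, so equality must hold.

The use of a positive semidefinite stress matrix appears in [9], and our first-variation formula is of the type due to Csikós [14]. The convexity in Lemma 7 is the exponent-zero limit of a theorem of Ball [15] (compare [16]), and we follow the Busemann–Ball argument.

We use the Prékopa–Leindler inequality, including its consequence that marginals of log-concave functions are log-concave. We also use its equality case.

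**Dubuc's theorem [17].** *Let $0<\theta<1$. Let $F_0,F_1,F\ge0$ be functions on $\mathbb R^m$ with the same finite positive integral, such that $F((1-\theta)y_0+\theta y_1)\ge F_0(y_0)^{1-\theta}F_1(y_1)^\theta$ for all $y_0,y_1$. Then there is $\xi\in\mathbb R^m$ with $F_0(y)=F(y+\theta\xi)=F_1(y+\xi)$ for almost every $y$.*

## 2. The stress matrix

Fix an admissible pair. Extend $U$ to negative arguments by its tangent line at $0$. For $\rho\ge0$ and $\tau\in\mathbb R$ put
$$Q(\rho,\tau)=\int_\rho^\infty f(s^2/2+\tau)\,k(s)\,ds .$$

**Lemma 5.** *The function $Q$ is positive, log-concave, and strictly decreasing in $\rho$. There are $C,\varepsilon>0$ such that, whenever $A:=\rho^2/2+\tau\ge0$,*
$$Q+|Q_\rho|+|Q_\tau|\le Ce^{C\rho-\varepsilon A}.\tag{1}$$

*Proof.* The assumptions give $f(a)+|f'(a)|\le Ce^{-\varepsilon a}$ for $a\ge0$. For $s\ge\rho$ we have $s^2/2+\tau\ge A+(s-\rho)^2/2$ and $k(s)\le Ce^{C\rho}e^{C(s-\rho)}$. This proves (1). Positivity and strict monotonicity follow from $f,k>0$.

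In case (A), the function $1_{\{s\ge\rho\}}f(s^2/2+\tau)k(s)$ is log-concave in $(s,\rho,\tau)$, and $Q$ is its marginal.

In case (B), $Q(\rho,\tau)=\widetilde Q(\rho^2/2,\tau)$, where $\widetilde Q(b,\tau)=\int_b^\infty f(a+\tau)\kappa(a)\,da$. The function $\widetilde Q$ is log-concave, being such a marginal, and it decreases in $b$. Since $\rho^2/2$ is convex, $Q$ is log-concave. ∎

Let $v_1,\dots,v_n$ be distinct, with closed Voronoi cells $C_1,\dots,C_n$. Set
$$\rho_i(x)=|x-v_i|,\qquad \tau_i(x)=\tfrac12\big(|x|^2-\rho_i(x)^2\big)=\langle x,v_i\rangle-\tfrac12|v_i|^2,$$
and define
$$P_i=-\int_{C_i}Q_\tau(\rho_i,\tau_i)\,dx,\qquad 
w_{ij}=\frac1{|v_i-v_j|}\int_{C_i\cap C_j}Q(\rho_i,\tau_i)\,d\mathcal H^{d-1}\quad(i\ne j).$$
By (1), the integrands have Gaussian decay in $x$, locally uniformly in $v$. On $C_i\cap C_j$ we have $(\rho_i,\tau_i)=(\rho_j,\tau_j)$, so $w_{ij}=w_{ji}$. The *stress matrix* is the symmetric matrix
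$$\Omega_{ij}=w_{ij}\quad(i\ne j),\qquad \Omega_{ii}=P_i-\sum_{j\ne i}w_{ij}.$$
For example, in the Gaussian case with $\varphi(s)=s^2/2$, the function $Q(\rho_i,\tau_i)$ is the Gaussian density and $P_i=\gamma(C_i)$.

For fixed $i$, the bisectors of the pairs $(v_i,v_j)$ are distinct hyperplanes. Hence, by dominated convergence, $\Omega$ is continuous on the set of configurations of distinct points.

Call $i,j$ *adjacent* if $w_{ij}>0$, that is, if the two cells share a facet. The adjacency graph is connected, because a generic segment between two cells avoids all faces of codimension two.

**Lemma 6.** *At a local minimizer of $D$, the points are distinct, $\Omega$ is positive semidefinite, and*
$$\sum_j\Omega_{ij}v_j=0\qquad\text{for every }i.\tag{2}$$

*Proof.* If two points coincide, moving one of them slightly enlarges the set $\{v_1,\dots,v_n\}$. This strictly decreases $D$, since $f>0$ and $\varphi$ is strictly increasing. So the points are distinct.

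For $x\ne v_i$, the chain rule gives
$$\nabla_x\big[Q(\rho_i,\tau_i)\big]=-f(|x|^2/2)\,k(\rho_i)\frac{x-v_i}{\rho_i}+Q_\tau(\rho_i,\tau_i)\,v_i .$$
The first term on the right is $f(|x|^2/2)\nabla_{v_i}\varphi(|x-v_i|)$, whose integral over $C_i$ is $\nabla_{v_i}D$. The function $Q(\rho_i,\tau_i)$ is locally Lipschitz, and the outer normal of $C_i$ on $C_i\cap C_j$ is $(v_j-v_i)/|v_j-v_i|$. At any configuration of distinct points, the divergence theorem therefore gives
$$\nabla_{v_i}D=P_iv_i+\sum_{j\ne i}w_{ij}(v_j-v_i)=\sum_j\Omega_{ij}v_j.\tag{3}$$
This proves (2).

Suppose some unit vector $e$ is orthogonal to all the $v_i$. For $b\in\mathbb R^n$ put $v_i(t)=v_i+tb_ie$. By (3),
$$\frac d{dt}D(v(t))=t\;b^{\mathsf T}\Omega(v(t))\,b .$$
Local minimality and continuity of $\Omega$ give $b^{\mathsf T}\Omega b\ge0$.

Otherwise the $v_i$ span $\mathbb R^d$, and their linear dependencies form a space of dimension $n-d\le1$. Each row of $\Omega$ is a dependency by (2), and each row is nonzero by connectedness. Hence $n=d+1\ge3$ and $\Omega=\pm aa^{\mathsf T}$ with all $a_i\ne0$. Two of the $a_i$ have the same sign, and the off-diagonal entries of $\Omega$ are nonnegative. So the sign is $+$. ∎

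## 3. Convexity on the cone over an interval

Let
$$\Lambda=\operatorname{pos}\big([-1,1]\times\{1\}\big)=\{(r,\zeta):|r|\le\zeta\}.$$
Let $g:\Lambda\to[0,\infty)$ be log-concave, Lipschitz near the apex, and integrable along each ray from the apex. Assume $\beta:=g(0,0)>0$. For $\lambda\in[-1,1]$ define
$$\Psi(\lambda)=\lim_{z\downarrow0}\Big(\int_z^\infty g(\lambda\zeta,\zeta)\frac{d\zeta}\zeta+\beta\log z\Big),\qquad N(\lambda)=e^{-\Psi(\lambda)/\beta}.$$
The limit exists by the Lipschitz condition.

By log-concavity, $\zeta\mapsto g(\lambda\zeta,\zeta)$ is positive and continuous on an interval $(0,T_\lambda)$, where $T_\lambda\le\infty$, and vanishes for $\zeta>T_\lambda$. So the equation
$$\int_{z_\lambda(u)}^\infty g(\lambda\zeta,\zeta)\frac{d\zeta}\zeta=u$$
defines a decreasing $C^1$ diffeomorphism $z_\lambda:(0,\infty)\to(0,T_\lambda)$. It satisfies
$$-\frac{z_\lambda'}{z_\lambda}=\frac1{g(\lambda z_\lambda,z_\lambda)},\qquad N(\lambda)=\lim_{u\to\infty}\frac{e^{-u/\beta}}{z_\lambda(u)}.\tag{4}$$

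**Lemma 7.** *The function $N$ is convex on $[-1,1]$. If it is affine, then for almost every $u>0$ the function $g$ takes the same positive value at the two points $(-z_{-1}(u),z_{-1}(u))$ and $(z_1(u),z_1(u))$ and at a convex combination of them with weights in $(0,1)$.*

*Proof.* Let $a,b\in[-1,1]$, $0<t<1$ and $\lambda=(1-t)a+tb$. Define functions $z$ and $\theta$ of $u$ by
$$\frac1z=\frac{1-t}{z_a}+\frac t{z_b},\qquad \theta=\frac{tz}{z_b}\in(0,1).$$
Then $1-\theta=(1-t)z/z_a$, and
$$(\lambda z,z)=(1-\theta)(az_a,z_a)+\theta(bz_b,z_b).$$
Write $G,G_a,G_b$ for the values of $g$ at these three points. By (4), $-z'/z=(1-\theta)/G_a+\theta/G_b$. Log-concavity and the arithmetic–geometric mean inequality give
$$1+E(u):=-G\,\frac{z'}z\ \ge\ G_a^{1-\theta}G_b^{\theta}\Big(\frac{1-\theta}{G_a}+\frac\theta{G_b}\Big)\ \ge\ 1.\tag{5}$$
Changing variables, we obtain
$$\int_{z(u)}^\infty g(\lambda\zeta,\zeta)\frac{d\zeta}\zeta\ \ge\ u+\int_0^uE .$$
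Add $\beta\log z(u)$ and let $u\to\infty$. By (4), $e^{-u/\beta}/z(u)$ tends to $(1-t)N(a)+tN(b)$. Therefore
$$N(\lambda)\le\big((1-t)N(a)+tN(b)\big)\exp\Big(-\frac1\beta\int_0^\infty E\Big).$$
Since $E\ge0$, this proves convexity.

If $N$ is affine, take $a=-1$, $b=1$ and $t=1/2$. Then $E=0$ almost everywhere. Equality throughout (5) means $G=G_a=G_b$. ∎

## 4. Two adjacent cells

**Proposition 8.** *Let $v_1,\dots,v_n$ be distinct and satisfy (2). Suppose that $w_{12}>0$ and $\Omega_{11},\Omega_{22}\ge0$. Then*
$$\Omega_{11}\Omega_{22}\le w_{12}^2 .$$
*If equality holds, then $\Omega_{11}=\Omega_{22}=w_{12}$, and reflection in the bisector of $v_1,v_2$ maps $C_1$ onto $C_2$.*

*Proof.* **Step 1: lifting the two cells.** Write $v_1=m+ce$ and $v_2=m-ce$, with $|e|=1$ and $c>0$. Put $\mu=\langle m,e\rangle$. For $j\ge3$, write $v_j=m+y_j+s_je$ with $y_j\in e^\perp$. For $y\in e^\perp$ and $(r,\zeta)\in\Lambda$ define
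$$\begin{aligned}
L_j(y,r,\zeta)&=\tfrac12(|y_j|^2+s_j^2-c^2)-\langle y,y_j\rangle+c\zeta-s_jr,\\
q(y,\zeta)&=y+(\zeta-c)e,\\
\tau(y,r,\zeta)&=\tfrac12(|m|^2-c^2)+\langle m,y\rangle+c\zeta+\mu r .
\end{aligned}$$
All these maps are affine. Expanding squares shows that, for $r=\zeta$ and $x=m+y+\zeta e$,
$$|q|=\rho_1(x),\qquad \tau=\tau_1(x),\qquad L_j=\tfrac12\big(|x-v_j|^2-|x-v_1|^2\big).\tag{6}$$
For $r=-\zeta$ and $x=m+y-\zeta e$, the same identities hold with the index $2$ in place of $1$.

Consider the polyhedra
$$K_\lambda=\{(y,\zeta):\ \zeta\ge0,\ L_j(y,\lambda\zeta,\zeta)\ge0\text{ for all }j\ge3\}.$$
In the coordinates $x=m+y+\zeta e$, the set $K_1$ is $C_1$, and $K_{-1}$ is the mirror image of $C_2$. Set
$$h(y,r,\zeta)=Q(|q|,\tau)\prod_{j\ge3}1_{\{L_j\ge0\}},\qquad g(r,\zeta)=\int_{e^\perp}h(y,r,\zeta)\,dy .$$
Since $Q$ is log-concave and decreasing in its first argument, $h$ is log-concave. Hence $g$ is log-concave. Also $\beta=g(0,0)=2cw_{12}>0$.

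We check the other hypotheses of Section 3. The quantity $|q|^2/2+\tau$ is affine in $r$ and equals $|m+y\pm\zeta e|^2/2$ at $r=\pm\zeta$. So (1) applies throughout $e^\perp\times\Lambda$. It gives Gaussian decay of $Q,Q_\rho,Q_\tau$ in $(y,\zeta)$, uniformly for $|r|\le\zeta$. In particular, $g$ is integrable along rays.

If $y_j\ne0$, the constraint $L_j\ge0$ is a half-space in $y$ whose boundary moves at bounded speed with $(r,\zeta)$. If $y_j=0$, then $L_j(y,0,0)$ is a constant. It is nonzero because $v_j\ne v_1,v_2$, and hence positive because $\beta>0$. Such a constraint is inactive near the apex. These facts and (1) show that $g$ is Lipschitz near the apex.

**Step 2: the derivative at an endpoint.** We claim that the left derivative of $\Psi$ at $1$ is
$$\Psi'(1)=-\mu P_1-\sum_{j\ge3}s_jw_{1j}.\tag{7}$$
We have
$$\Psi(\lambda)-\Psi(1)=\int_0^\infty\big(g(\lambda\zeta,\zeta)-g(\zeta,\zeta)\big)\frac{d\zeta}\zeta .$$
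For small $\eta>0$, the range $\zeta<\eta$ contributes at most $C\eta|\lambda-1|$ in absolute value, by the Lipschitz bound.

The remaining range is the increment of the integral of
$$W_\lambda=Q\big(|q|,\tau(y,\lambda\zeta,\zeta)\big)/\zeta$$
over the polyhedron $K_\lambda\cap\{\zeta\ge\eta\}$. At $\lambda=1$ its bounding hyperplanes are distinct. Both $W_\lambda$ and $\partial_\lambda W_\lambda$ are continuous with Gaussian decay. The derivative is therefore the integral of $\partial_\lambda W_\lambda$, plus the boundary integral of $W_1$ times the outward normal velocity.

Here $\partial_\lambda W_\lambda=\mu Q_\tau$. By (6), the gradient of $L_j(y,\zeta,\zeta)$ in $(y,\zeta)$ has norm $|v_1-v_j|$, so the $j$-th facet has outward velocity $-s_j\zeta/|v_1-v_j|$. The factor $\zeta$ cancels the denominator of $W_1$. Letting $\eta\downarrow0$ proves (7).

The $e$-component of (2) for $i=1$ reads
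$$(\mu+c)P_1-2cw_{12}+\sum_{j\ge3}(s_j-c)w_{1j}=0 .$$
Together with (7), this gives $\Psi'(1)=c(\Omega_{11}-w_{12})$. Since $\beta=2cw_{12}$,
$$N(1)-2N'(1)=N(1)\,\frac{\Omega_{11}}{w_{12}} .$$

**Step 3: the inequality.** By Lemma 7, $N$ lies above its tangent line at $1$. Exchanging the indices $1$ and $2$ changes the signs of $e$, $\mu$ and the $s_j$, and so replaces $N(\lambda)$ by $N(-\lambda)$. Thus
$$N(-1)\ge N(1)\frac{\Omega_{11}}{w_{12}},\qquad N(1)\ge N(-1)\frac{\Omega_{22}}{w_{12}}.\tag{8}$$
Multiplying gives $\Omega_{11}\Omega_{22}\le w_{12}^2$.

**Step 4: equality.** If equality holds, both inequalities in (8) are equalities. The tangent to $N$ at $1$ then coincides with the chord over $[-1,1]$, so $N$ is affine.

Write $z_\pm=z_{\pm1}(u)$. Choose $u$ for which the conclusion of Lemma 7 holds, with weight $\theta$, and for which $z_-\ne c$. Almost every $u$ qualifies. Apply Dubuc's theorem to the slices of $h$ over the three points in that lemma. It yields $\xi\in e^\perp$ such that, for almost every $y$, the function $h$ takes the same value at
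$$(y,-z_-,z_-),\qquad (y+\xi,z_+,z_+),$$
and at their convex combination with weights $1-\theta,\theta$. This value is positive for a set of $y$ of positive measure.

For such $y$, let $q_\pm$ and $\tau_\pm$ be the values of $q$ and $\tau$ at the two points. Let $q_\theta,\tau_\theta$ be the corresponding convex combinations. Equality then holds throughout
$$Q(|q_\theta|,\tau_\theta)\ \ge\ Q\big((1-\theta)|q_-|+\theta|q_+|,\tau_\theta\big)\ \ge\ Q(|q_-|,\tau_-)^{1-\theta}Q(|q_+|,\tau_+)^\theta .$$
Since $Q$ is strictly decreasing in its first argument, the triangle inequality for $q_\theta$ is an equality. So $q_-$ and $q_+$ are linearly dependent.

The vector $q_+-q_-=\xi+(z_+-z_-)e$ does not depend on $y$. If it were nonzero, all these vectors $q_-=y+(z_--c)e$ would lie on the line it spans. But $z_-\ne c$, so that line contains at most one of them, whereas $d\ge2$ provides infinitely many. Hence $\xi=0$ and $z_+=z_-$.

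By continuity, $z_1\equiv z_{-1}$. So $N(1)=N(-1)$ by (4), and equality in (8) gives $\Omega_{11}=\Omega_{22}=w_{12}$.

Also $T_1=T_{-1}$. Since $\xi=0$ and $Q>0$, the slices of $K_1$ and $K_{-1}$ agree up to null sets at almost every height below $T_1$. Above $T_1$ the slices of both are null. Both sets are closed and convex with nonempty interior, so $K_1=K_{-1}$. ∎

## 5. Proofs of Theorems 1 and 2 and Corollary 4

**Proof of Theorem 2.** Take a minimizing sequence in which each point either converges or tends to infinity. Keep the finite limits, and replace the escaping points by arbitrary points. By Fatou's lemma, the resulting configuration is a minimizer.

Now let $v$ be any local minimizer, and let $i,j$ be adjacent. By Lemma 6, $\Omega$ is positive semidefinite, so $\Omega_{ii},\Omega_{jj}\ge0$ and $\Omega_{ii}\Omega_{jj}\ge w_{ij}^2$. Proposition 8 therefore holds with equality, and
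$$\Omega_{ii}=\Omega_{jj}=\Omega_{ij}.$$
The quadratic form of $\Omega$ thus vanishes on the difference of the $i$-th and $j$-th coordinate vectors. That difference lies in the kernel, so rows $i$ and $j$ are equal.

By connectedness, all rows are equal. By symmetry, all entries of $\Omega$ equal a single number $w>0$. Thus every pair is adjacent, and (2) gives $\sum_iv_i=0$.

Use the notation of Section 4, and let $j\ge3$. Since $w_{1j}>0$, there is $(y,\zeta)\in K_1$ with $\zeta>0$ and $L_j(y,\zeta,\zeta)=0$. As $K_1=K_{-1}$,
$$0\le L_j(y,-\zeta,\zeta)=2s_j\zeta .$$
So $s_j\ge0$. Likewise $w_{2j}>0$ gives $s_j\le0$. Hence $s_j=0$, which means $|v_j-v_1|=|v_j-v_2|$.

The same argument applies to every triple of indices, so all pairwise distances are equal. Together with $\sum_iv_i=0$, this says that $v$ is a centred regular simplex. ∎

**Proof of Theorem 1.** The pair $f(a)=(2\pi)^{-d/2}e^{-a}$, $\varphi(s)=s^p$ is admissible under (A). So a global minimizer exists, and every local minimizer has the form $(tu_i)_i$ with $t>0$. The Voronoi cells of this configuration do not depend on $t$, and
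$$t\mapsto\sum_i\int_{C_i}|x-tu_i|^p\,d\gamma(x)$$
is strictly convex, because the integrand is strictly convex for $x\notin\mathbb Ru_i$. So the radius is unique.

For $p=2$ the error equals $d+t^2-2t\,\mathbb E\max_i\langle X,u_i\rangle$. The vector $(\langle X,u_i\rangle)_i$ has the law of $\sqrt{n/(n-1)}\,(Z_i-\bar Z)_i$, where the $Z_i$ are independent standard normal variables with average $\bar Z$. Its expected maximum is $\sqrt{n/(n-1)}\,M_n$. Minimizing over $t$ finishes the proof. ∎

Within the span of the simplex, the optimal cells are the cones $\operatorname{pos}(-u_j:j\ne i)$. These are the cones $C^{\triangle}_{n-1}(-1/n)$ over regular simplices studied in [1].

**Proof of Corollary 4.** Replace each $A_i$ by $A_i\times\mathbb R^n$. This leaves the sum unchanged, and Theorem 1 applies in dimension $d'=d+n$. Let $v_i$ be the Gaussian centroid of $A_i$. Then
$$d'-\sum_i\gamma(A_i)|v_i|^2=\sum_i\int_{A_i}|x-v_i|^2d\gamma\ \ge\ \mathbb E\min_i|X-v_i|^2\ \ge\ d'-\frac n{n-1}M_n^2 .$$
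Equality forces $v$ to be the optimal simplex and the partition to be its Voronoi partition, up to null sets. Conversely, the points of the optimal simplex are the centroids of their cells, by stationarity, so that partition gives equality. ∎

## 6. Proof of Theorem 3, and the cap theorem as a limit

Call $(f,\varphi)$ *good* if the infimum of $D$ over centred regular simplices equals its infimum over all configurations. Admissible pairs are good. Goodness is preserved under uniform limits of the functionals $D$. It is also preserved under decreasing pointwise limits, because two infima commute.

**The step loss.** First let $f$ satisfy the first condition of admissibility. For $l\in\mathbb N$ put
$$\kappa_l(b)=l\,e^{-2l|b-R^2/2|},\qquad\varphi_l(s)=\int_0^{s^2/2}\kappa_l(b)\,db .$$
Then $(f,\varphi_l)$ is admissible under (B). We have $0\le\varphi_l\le1$, and $\varphi_l\to1_{\{s>R\}}$ uniformly outside each neighbourhood of $R$.

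The set where $\big|\min_i|x-v_i|-R\big|<\eta$ lies in $n$ shells of total volume $O(\eta)$, uniformly in $v$. Since the density is bounded and integrable, the functionals converge uniformly. So $(f,1_{\{s>R\}})$ is good.

**General densities.** Let $f=e^{-U}$ be as in Theorem 3. After changing at most two values, $U$ is lower semicontinuous. Extend it to negative arguments by $U(0)$ if it is nondecreasing, and by $+\infty$ otherwise. Convexity and integrability give $U(a)\ge\varepsilon a-C$ for some $\varepsilon,C>0$. The Moreau envelopes
$$U_l(a)=\inf_b\big(U(b)+l(a-b)^2\big),\qquad l\in\mathbb N,$$
are convex, have Lipschitz derivatives, and increase pointwise to $U$. They satisfy $U_l(a)\ge\varepsilon a-C-\varepsilon^2/4$, and they are nondecreasing if $U$ is.

Let $\varphi$ be any of the losses in Theorem 3. Then $(e^{-U_l},\varphi)$ is good: by the preceding argument for the step loss, by (B) for $p\ge2$, and by (A) for $p\ge1$ when $f$ is nonincreasing. The corresponding functionals decrease to $D$ by dominated convergence. So $(f,\varphi)$ is good.

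Finally, $t\mapsto D((tu_i)_i)$ is continuous on $[0,\infty)$ and tends to its supremum as $t\to\infty$. It therefore attains its infimum. ∎

**Recovering the cap inequality of [10].** Let $a_1,\dots,a_n$ be unit vectors, let $0<\alpha<\pi/2$, and put $R=\sin\alpha$. Let $\nu_\eta$ be the uniform distribution on the shell $1\le|x|\le1+\eta$, and let $\sigma$ be normalized surface measure. Any point of the shell that lies in $B(tu_i,R)$, with $t\ge0$, makes an angle at most $\alpha$ with $u_i$. So Theorem 3 gives
$$\nu_\eta\Big(\bigcup_iB(a_i\cos\alpha,R)\Big)\le\sigma\Big(\bigcup_i\operatorname{Cap}(u_i,\alpha)\Big).$$
As $\eta\downarrow0$, the left side tends to $\sigma\big(\bigcup_i\operatorname{Cap}(a_i,\alpha)\big)$. For $\alpha\ge\pi/2$, the regular caps already cover the sphere.

**Rotation invariance alone is not enough.** Equal-norm optimality holds for every rotation-invariant source, but the unrestricted statement does not. Take $n=p=2$, put mass $1-\varepsilon$ at the origin, and spread mass $\varepsilon$ uniformly on the unit sphere. Every pair $\{v,-v\}$ has error at least $\varepsilon-\varepsilon^2$. A pair $\{0,v\}$ with $|v|=1/2$ has error $(1-c_d)\varepsilon$ for some $c_d>0$, which is smaller when $\varepsilon$ is small. So some hypothesis on the radial profile is necessary.
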